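\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\sU}{\mathcal U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\setcounter{tocdepth}{1}

\title{Effectivity of zero-cycles on hypersurfaces}
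\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Chow group of zero-cycles of a variety is called bounded if there is an integer $N$ such that, over every extension of the ground field, all zero-cycles of degree at least $N$ are rationally equivalent to effective ones. We show that boundedness fails for the very general hypersurface of any degree $d\ge4$ and any dimension $n\ge2$, in every characteristic. More precisely, a sum of $M$ independent generic points is not equivalent, modulo constant cycles, to an effective cycle of smaller degree. The same holds for hypersurface sections of an arbitrary smooth projective variety. The proof specializes zero-cycles to an affine quadric bundle and measures the length of a sum of symbols.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

On a curve of genus $g$, every divisor of degree at least $g$ is equivalent to an effective divisor, whatever the ground field. Mumford \cite{Mumford} showed that nothing of the kind holds for zero-cycles on a complex surface with a non-zero holomorphic two-form. For a rationally connected variety the question is empty over an algebraically closed field, but it has content over function fields. Colliot-Th\'el\`ene \cite{CT}, developing work of Coray \cite{Coray}, proved that zero-cycles of large degree on a del Pezzo surface in characteristic zero are effective up to rational equivalence, with a bound independent of the field.

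Voisin \cite{V2} showed that this boundedness property does not extend to all Fano hypersurfaces. Her approach uses the differential forms on Koll\'ar's degenerations in positive characteristic \cite{Kollar,Totaro}. These forms exist only when the degree is at least about two thirds of the dimension. They give no information on hypersurfaces of fixed degree and large dimension, which are unirational in characteristic zero \cite{HMP}.

In this paper we settle the question for very general hypersurfaces of every degree $d\ge4$. Throughout, $k$ is an uncountable algebraically closed field of arbitrary characteristic.

\begin{introthm}[Theorem~\ref{thm:main}, Corollary~\ref{cor:main}]
Let $Y\subset\P^N_k$ be a smooth projective variety of dimension $n+1\ge3$, for instance $Y=\P^{n+1}_k$. Let $X\subset Y$ be a very general hypersurface section of degree $d\ge4$. For $M\ge1$ put $F=k(X^M)$, and let $\delta_1,\dots,\delta_M\in X(F)$ be the points given by the projections. If
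\[
\delta_1+\dots+\delta_M=z+z_0+2z'\quad\text{in }\CH_0(X_F),
\]
with $z$ effective and $z_0$ defined over $k$, then $\deg z\ge M$.

In particular, $\CH_0$ of $X$ is unbounded: in each degree there is a zero-cycle, over a finitely generated extension of $k$, which is not rationally equivalent to an effective cycle.
\end{introthm}

The inequality is optimal. Curves, quadrics and cubic surfaces have bounded $\CH_0$. Among very general hypersurfaces, this leaves the cubics of dimension at least three, about which we prove nothing.

Our second result is the counterpart of infinite-dimensionality in Mumford's sense.

\begin{introthm}[Theorem~\ref{thm:main}, Corollary~\ref{cor:main}]
With $X$ as above, put $m_0=\max\{2,\lfloor(n+1)/3\rfloor\}$. The class of $\delta_1+\dots+\delta_M$ does not descend to a subfield of $F$ of transcendence degree less than $m_0M$ over $k$. Moreover, $\Sym^MX$ is not stably birational to a variety of dimension less than $m_0M$.
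\end{introthm}

For $M=1$, the first theorem says that $X$ has no decomposition of the diagonal modulo $2$. For hypersurfaces in characteristic different from $2$, the absence of a decomposition of the diagonal is due to Hotchkiss \cite{Hotchkiss} if $d\ge5$ and to B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} if $d=4$. Their work rests on the specialization method of Voisin, Colliot-Th\'el\`ene--Pirutka and Schreieder \cite{V1,CTP,Schreieder}. Our concern is with large $M$, where non-triviality of $\CH_0$ is not enough, as the example of curves shows.

We replace differential forms by a homomorphism
\[
\rho:\CH_0(X_\Omega)\to\textstyle\bigwedge^m\F_2^{mM},
\]
where $\Omega\supset k_0(X^M)$ is a valued field, $k_0$ is a field of definition, and $m\ge m_0$. It sends $\delta_1,\dots,\delta_M$ to decomposable elements in disjoint sets of basis vectors. The main point is that it also sends every closed point, of any degree, to a decomposable element. Both theorems then follow by linear algebra.

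Several ingredients of $\rho$ come from earlier work. The use of subforms of Pfister forms to control a symbol goes back to Colliot-Th\'el\`ene--Ojanguren \cite{CTO} and Schreieder \cite{Schreieder}. The valuation estimate in Lemma~\ref{lem:support} is of the kind used in \cite{Hotchkiss,BBPZ}. From \cite{BBPZ} we take the idea of obtaining a quadric bundle from products of quadrics through a toric variety, with different weights on the normal coordinates. Our toric varieties and equations are different, and we give the construction in full. Specialization to an open part of a degenerate fiber is used in \cite{Totaro}, \cite[\S1]{CL} and \cite{LZ}.

The paper has five sections. Section~\ref{sec:bounded} introduces the two invariants of the generic zero-cycle that we estimate. In Section~\ref{sec:pairing} we pair zero-cycles on certain affine quadric bundles with a symbol, and in Section~\ref{sec:local} we study norms of symbols over iterated Laurent series fields. Section~\ref{sec:quartic} realizes the quadric bundles as limits of quartics. We construct $\rho$ and prove the theorems in Section~\ref{sec:main}.

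\section{The generic zero-cycle}\label{sec:bounded}

Let $X$ be an integral projective $k$-variety. We write $\delta^{(M)}=\delta_1+\dots+\delta_M$ for the generic zero-cycle of degree $M$ on $X_{k(X^M)}$, and keep this notation after extending the field.

\begin{definition}
1. We say that $X$ has \emph{bounded} $\CH_0$ if there is an integer $N$ such that, for all fields $F\supset k$, each zero-cycle of degree at least $N$ on $X_F$ is rationally equivalent to an effective cycle.

2. Let $\ell_M(X)$ be the least degree of an effective cycle $z$, possibly zero, on $X_{k(X^M)}$ such that $\delta^{(M)}-z$ lies in the image of
\[
\CH_0(X)\to\CH_0(X_{k(X^M)})/2.
\]

3. Let $e_M(X)$ be the least value of $\trdeg_kF_0$, where $k\subset F_0\subset F$, the field $F$ is a finitely generated purely transcendental extension of $k(X^M)$, and $\delta^{(M)}$ lies in the image of $\CH_0(X_{F_0})\to\CH_0(X_F)/2$.
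\end{definition}

Clearly $\ell_M(X)\le M$ and $e_M(X)\le M\dim X$.

\begin{lemma}\label{lem:basic}
1. Suppose $\ell_M(X)=M$, and let $x\in X(k)$. Then the cycle $\delta^{(M)}-x$, of degree $M-1$, is not rationally equivalent to an effective cycle.

2. If $\Sym^MX$ is stably birational to $Z$, then $\dim Z\ge e_M(X)$.
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), write $k(\Sym^MX)(u)=k(Z)(u')$ with finite sets of variables $u,u'$. The cycle $\delta^{(M)}$ is the base change of a closed point over $k(\Sym^MX)$, so it is defined over $k(Z)(u')$. The map $\CH_0(X_{k(Z)})\to\CH_0(X_{k(Z)(u')})$ is onto, by homotopy invariance and localization. Take $F=k(X^M)(u)$ and $F_0=k(Z)$.
\end{proof}

An element of an exterior power $\bigwedge^mV$ is \emph{decomposable} if it is a product of $m$ vectors. We count zero as decomposable.

\begin{lemma}\label{lem:rank}
Let $m\ge2$, let $V$ be a vector space with basis $\epsilon_{ij}$, $1\le i\le M$, $1\le j\le m$, and put
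\[
\omega=\sum_{i=1}^M\epsilon_{i1}\wedge\dots\wedge\epsilon_{im}.
\]
If $\omega\in\bigwedge^mV_0$ for a subspace $V_0\subset V$, then $V_0=V$. In particular, $\omega$ is not a sum of fewer than $M$ decomposable elements.
\end{lemma}

\begin{proof}
Since $m\ge2$, contracting $\omega$ with the elements of the dual basis gives, up to sign, distinct basis elements of $\bigwedge^{m-1}V$. Hence no non-zero linear form contracts $\omega$ to zero, and so no such form vanishes on $V_0$. A sum of $M'$ decomposable elements lies in $\bigwedge^mV_0$ for some $V_0$ of dimension at most $mM'$.
\end{proof}

\section{A symbol on an affine quadric bundle}\label{sec:pairing}

For a field $K$ let $\mathrm k_*(K)$ be its Milnor $K$-theory modulo $2$. We use residues $\partial_\nu$ and norms $N_{K'/K}$, with their transitivity, projection and base change formulas, and the following two facts; see \cite[Chapter~7]{GS} and \cite[\S\S1--2]{Rost}.
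\begin{enumerate}
\item[(R1)] If $K/L$ is a function field in one variable and $\xi\in\mathrm k_*(K)$, then $\sum_\nu N_{\kappa(\nu)/L}\,\partial_\nu\xi=0$. The sum is over the discrete valuations of $K$ that are trivial on $L$.
\item[(R2)] For a finite extension $K'/K$ of complete discretely valued fields, with residue fields $\kappa'/\kappa$, one has $\partial\circ N_{K'/K}=N_{\kappa'/\kappa}\circ\partial$.
\end{enumerate}

The next lemma is classical \cite{EL}. We include a proof that works in all characteristics. For $I\subset\{1,\dots,m\}$ write $v^I=\prod_{i\in I}v_i$.

\begin{lemma}\label{lem:Pfister}
Let $K$ be a field in which $-1$ is a square. Let $v_1,\dots,v_m\in K^\times$ and $\alpha=\{v_1,\dots,v_m\}\in\mathrm k_m(K)$. Put $b=\sum_Iv^Iz_I^2$, with $z_I\in K$ not all zero. If $b\ne0$, then $\alpha\cdot\{b\}=0$. If $b=0$, then $\alpha=0$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Note that $\{a,a\}=\{a,-1\}=0$ for all $a\in K^\times$. Write $\alpha=\alpha'\cdot\{v_m\}$ and $b=b'+v_mb''$, where $b',b''$ are the corresponding sums in $v_1,\dots,v_{m-1}$. We may assume $\alpha'\ne0$. By induction, $b'$ and $b''$ are not both zero, and $\alpha'$ annihilates the symbol of each non-zero one.

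If $b=0$, then $v_m=-b'/b''$, and so $\alpha=0$. Suppose $b\ne0$. The assertion is clear if $b'=0$ or $b''=0$. Otherwise, multiplying the Steinberg relation $\{b'/b,v_mb''/b\}=0$ by $\alpha'$ gives $\alpha'\cdot\{b,v_m\}=0$.
\end{proof}

Now let $v_1,\dots,v_m$ be the coordinates on $\G_{\mathrm m}^m$. A \emph{monomial} is a Laurent monomial in the $v_i$ with coefficient $1$. Its \emph{parity} is its exponent vector modulo $2$.

\begin{definition}\label{def:datum}
A \emph{datum of type $(m,r)$}, with $r\ge1$, consists of monomials $a_1,\dots,a_r$ and an expression
\[
f=\sum_{j=1}^lb_jG_j^2,
\]
where each $b_j$ is a monomial and each $G_j$ is a non-empty sum of monomials. We require the following.
\begin{enumerate}
\item The monomials $a_1,\dots,a_r,b_1,\dots,b_l$ have pairwise distinct parities.
\item For each $j$, the terms of $G_j$ have pairwise distinct parities.
\item The exponent of $a_1$ lies in the interior of the convex hull in $\mathbb R^m$ of the exponents of the monomials $b_jg^2$, where $1\le j\le l$ and $g$ is a term of $G_j$.
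\end{enumerate}
\end{definition}

Fix a datum, a field $L$ in which $-1$ is a square, and $c\in L^\times$. Let $U_L\subset\G_{\mathrm m}^m\times\A^r$ be the $L$-scheme defined by
\begin{equation}\label{eq:U}
\sum_{i=1}^ra_iy_i^2+f-c\,a_1y_1=0,
\end{equation}
and put $\alpha=\{v_1,\dots,v_m\}$. The scheme $U_L$ is not proper, but $\alpha$ vanishes at infinity in the following sense.

\begin{lemma}\label{lem:support}
Let $K\supset L$ be a field with a discrete valuation $\nu$ trivial on $L$, and let $(v,y)\in U_L(K)$. If this point does not extend to the valuation ring, then $\partial_\nu(\{g\}\cdot\alpha)=0$ for every $g\in K^\times$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field. A uniformizer determines a leading term homomorphism $K^\times\to\kappa(T)^\times$, $x\mapsto\tilde x$, with $\tilde x\in\kappa^\times T^{\nu(x)}$. The residue of a symbol at $\nu$ equals the residue at $T=0$ of the symbol of leading terms. We may therefore suppose that
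\[
\{\tilde v_1,\dots,\tilde v_m\}\ne0\quad\text{in }\mathrm k_m(\kappa(T)),
\]
and must show that the point extends.

For monomials $\mu_i$ of pairwise distinct parities and any $z_i\in K$, we have
\begin{equation}\label{eq:min}
\nu\Big(\sum_i\mu_iz_i^2\Big)=\min_i\nu(\mu_iz_i^2).
\end{equation}
Indeed, otherwise the leading terms of the summands of least valuation would add up to zero, contradicting Lemma~\ref{lem:Pfister} over $\kappa(T)$.

By \eqref{eq:min}, $\nu(G_j)$ is the least valuation of a term of $G_j$. In particular $G_j\ne0$. Applying \eqref{eq:min} to $\sum a_iy_i^2+\sum b_jG_j^2=ca_1y_1$, we find that $y_1\ne0$ and
\[
\nu(a_iy_i^2)\ge\nu(a_1y_1),\qquad \nu(b_j\mu^2)\ge\nu(a_1y_1)
\]
for all $i$, all $j$ and all terms $\mu$ of $G_j$. The first inequality, with $i=1$, gives $\nu(y_1)\ge0$. The second then gives $\nu(b_j\mu^2)\ge\nu(a_1)$.

Thus the linear function on $\mathbb R^m$ with coefficients $\nu(v_i)$ attains its minimum on the polytope of Definition~\ref{def:datum}(3) at an interior point. It is therefore zero, and all $v_i$ are units. The first inequality now gives $\nu(y_i)\ge0$ for every $i$.
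\end{proof}

\begin{proposition}\label{prop:pairing}
The assignment $P\mapsto N_{L(P)/L}\,\alpha(P)$ on closed points defines a homomorphism
\[
\theta:\CH_0(U_L)\to\mathrm k_m(L),
\]
compatible with extension of $L$.
\end{proposition}

\begin{proof}
Let $C\subset U_L$ be an integral closed curve and $g\in L(C)^\times$. Apply (R1) to $\{g\}\cdot\alpha$. The valuations with no center on $C$ contribute zero, by Lemma~\ref{lem:support}. If $\nu$ has center $P\in C$, the $v_i$ are units at $\nu$, and its contribution is
\[
\nu(g)\,[\kappa(\nu):L(P)]\cdot N_{L(P)/L}\,\alpha(P).
\]
These terms add up to $\theta(\operatorname{div}g)$, which is therefore zero. The last assertion is the base change formula for norms.
\end{proof}

\section{Norms of symbols over Laurent series fields}\label{sec:local}

Let $\kappa$ be an algebraically closed field, let $e\ge m$, and put
\begin{equation}\label{eq:L}
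E=\kappa((t_1))\cdots((t_e)),\qquad L=E((s)).
\end{equation}
Each $x\in L^\times$ has a leading monomial $s^jt^u$, with $j\in\Z$ and $u\in\Z^e$. The pair $(j,u)$ is its value under a valuation of rank $e+1$. We set $\val(x)=u$. This is a homomorphism $L^\times\to\Z^e$ that vanishes on $\kappa((s))^\times$.

Put $V=\F_2^e$. For any valuation, the values of $x$ and $1-x$ are equal, or one of them is zero. Hence there is a homomorphism
\[
\val:\mathrm k_m(L)\to\textstyle\bigwedge^mV,\qquad
\{x_1,\dots,x_m\}\mapsto\val(x_1)\wedge\dots\wedge\val(x_m).
\]

\begin{lemma}\label{lem:norm}
Let $L'/L$ be a finite extension and $x_1,\dots,x_m\in L'^\times$. Then $\val(N_{L'/L}\{x_1,\dots,x_m\})$ is decomposable.
\end{lemma}

\begin{proof}
The field $L'$ is complete for a discrete valuation, and its residue field is finite over $E$. Continuing, we obtain a chain of $e+1$ complete discretely valued fields whose last residue field is $\kappa$. Composing the residues gives
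\[
\Res_{L'}:\mathrm k_{e+1}(L')\to\mathrm k_0(\kappa)=\F_2.
\]
A choice of local parameters gives a valuation $L'^\times\to\Z^{e+1}$; let $w$ be its reduction modulo $2$. On a symbol, $\Res_{L'}$ is the determinant of the vectors obtained by applying $w$ to the entries. The same holds for $L$, and (R2) gives $\Res_L\circ N_{L'/L}=\Res_{L'}$.

Put $\xi=N_{L'/L}\{x_1,\dots,x_m\}$ and $q=e-m$. For $u_1,\dots,u_q\in\Z^e$, the projection formula gives, in $\bigwedge^eV=\F_2$,
\begin{align*}
\val(\xi)\wedge u_1\wedge\dots\wedge u_q
&=\Res_L\big(\xi\cdot\{s,t^{u_1},\dots,t^{u_q}\}\big)\\
&=\det\big(w(x_1),\dots,w(x_m),w(s),w(t^{u_1}),\dots,w(t^{u_q})\big).
\end{align*}
If $w(x_1),\dots,w(x_m),w(s)$ are dependent, this vanishes identically, and $\val(\xi)=0$. Otherwise, the quotient of $\F_2^{e+1}$ by their span has dimension $q$. The right-hand side is the pullback of the determinant on this quotient along the linear map $u\mapsto w(t^u)$. It is therefore a product of $q$ linear forms on $V$. The isomorphism $\bigwedge^mV\cong\bigwedge^qV^\vee$ matches decomposable elements with decomposable elements, which proves the lemma.
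\end{proof}

\begin{lemma}\label{lem:trdeg}
Let $k'\subset\kappa((s))$ be a subfield, and let $k'\subset L_0\subset L$. Then $\val$ maps the image of $\mathrm k_m(L_0)$ into $\bigwedge^mV_0$, for a subspace $V_0\subset V$ of dimension at most $\trdeg_{k'}L_0$.
\end{lemma}

\begin{proof}
Elements of $L^\times$ with linearly independent images in $\Z^e$ are algebraically independent over $k'$. Indeed, the terms of a polynomial in them have distinct valuations. So $\val(L_0^\times)\subset\Z^e$ is free of rank at most $\trdeg_{k'}L_0$. Let $V_0$ be its image in $V$.
\end{proof}

\section{Quadric bundles as limits of quartics}\label{sec:quartic}

The degree of \eqref{eq:U} may be large. Following the idea of \cite[\S4]{BBPZ}, we lower it by giving certain monomials their own coordinates. The variables $y_i$ measure the difference between these coordinates and the monomials.

\begin{definition}\label{def:quartic}
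A datum of type $(m,r)$ is \emph{quartic} if there are a list of monomials
\[
\mu_0=1,\quad\mu_1=v_1,\ \dots,\ \mu_m=v_m,\quad\mu_{m+1},\dots,\mu_h\qquad(m\le h\le m+r)
\]
and a bijection $\sigma:\{m+1,\dots,m+r\}\to\{1,\dots,r\}$ with the following properties.
\begin{enumerate}
\item For $m<i\le h$ there are two identities, possibly equal,
\[
\mu_i\mu_j=\mu_p\mu_q,\qquad\mu_i\mu_{j'}=\mu_{p'}\mu_{q'},
\]
with $j,p,q,j',p',q'<i$ and $a_{\sigma(i)}=\mu_j\mu_{j'}$.
\item For $i>h$, the monomial $a_{\sigma(i)}$ is a product $\mu_j\mu_{j'}$ of two members of the list.
\item The polynomial $f$ is an integral linear combination of products of four members of the list.
\end{enumerate}
In case (1) we call $a_{\sigma(i)}$ the \emph{coefficient of $\mu_i$}. In case (2) we call it a \emph{free coefficient}.
\end{definition}

\begin{lemma}\label{lem:limit}
Consider a quartic datum, and let $c,\pi$ be indeterminates. There are a polynomial $\Phi\in\Z[c,\pi^{\pm1}][\xi_1,\dots,\xi_{m+r}]$ of degree at most four in $\xi$, and a substitution $\xi=\xi(v,y)$ with entries in $\Z[\pi][v^{\pm1},y]$, such that:
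\begin{enumerate}
\item after inverting $\pi$, the substitution is an open immersion of $\G_{\mathrm m}^m\times\A^r$ into $\A^{m+r}$;
\item $\Phi(\xi(v,y))$ lies in $\Z[c,\pi][v^{\pm1},y]$ and reduces modulo $\pi$ to the left-hand side of \eqref{eq:U}.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\xi_0=1$ and $w_i=h+1-i$, and substitute
\[
\xi_i=\begin{cases}
v_i&1\le i\le m,\\
\mu_i+\pi^{w_i}y_{\sigma(i)}&m<i\le h,\\
y_{\sigma(i)}&h<i\le m+r.
\end{cases}
\]
Property (1) is clear.

For $m<i\le h$, use the identities of Definition~\ref{def:quartic}(1) to form the quadrics
\[
Q_i=\xi_i\xi_j-\xi_p\xi_q,\qquad Q_i'=\xi_i\xi_{j'}-\xi_{p'}\xi_{q'}.
\]
For $l<i$ we have $\xi_l\equiv\mu_l$ modulo $\pi^{w_i+1}$. Hence $\pi^{-w_i}Q_i$ is integral after substitution and reduces to $\mu_jy_{\sigma(i)}$. Likewise $\pi^{-w_i}Q_i'$ reduces to $\mu_{j'}y_{\sigma(i)}$. Set
\[
A_i=\pi^{-2w_i}Q_iQ_i',\qquad B_i=\pi^{-w_i}Q_i\,\xi_{j'}.
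\]
For $i>h$, set $A_i=\xi_j\xi_{j'}\xi_i^2$ and $B_i=\xi_j\xi_{j'}\xi_i$, with $j,j'$ as in Definition~\ref{def:quartic}(2). In both cases $A_i$ reduces to $a_{\sigma(i)}y_{\sigma(i)}^2$ and $B_i$ reduces to $a_{\sigma(i)}y_{\sigma(i)}$.

Finally, choose a polynomial $f_4$ of degree at most four with $f_4(\mu_1,\dots,\mu_h)=f$. We may take
\[
\Phi=\sum_{i>m}A_i+f_4(\xi_1,\dots,\xi_h)-c\,B_{\sigma^{-1}(1)}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:data}
For each $n\ge2$ there is a quartic datum of type $(m,r)$ with $m+r=n+1$ and $m\ge\max\{2,\lfloor(n+1)/3\rfloor\}$.
\end{proposition}

\begin{proof}
Write $p_j=v_jv_{j+1}$. We can append $p_1$ to the list $1,v_1,\dots,v_m$ with coefficient $1$, using the identity $p_1\cdot1=v_1v_2$ twice. For $j\ge2$ we can append $p_j$ after $p_{j-1}$ with coefficient $v_{j-1}$, using
\[
p_j\cdot1=v_jv_{j+1},\qquad p_j\cdot v_{j-1}=p_{j-1}v_{j+1}.
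\]

\emph{The case $2\le n\le4$.} Take $m=2$ and append nothing. As free coefficients take the first $n-1$ of the monomials $a_1=v_1v_2$, $v_1$, $v_2$. Put
\[
f=(1+v_1+v_2+v_1v_2)^2,
\]
with $b_1=1$. The polytope is $[0,2]^2$, and $(1,1)$ is an interior point.

\emph{The case $5\le n\le13$.} Take $m=3$ if $n\le6$, and $m=4$ otherwise. Put $a_1=v_1\cdots v_m$ and
\[
f=a_1\Big(v_1+\frac{v_2}{v_1}+\dots+\frac{v_m}{v_{m-1}}+\frac1{v_m}\Big).
\]
Here the $b_j$ are the $m+1$ terms of $f$, and $G_j=1$. Their exponents are the vertices of an $m$-simplex whose barycenter is the exponent of $a_1$.

For $m=3$, append $p_1$, with coefficient $1$. The terms of $f$ have degree at most four in $v$, and their parities are those of
\[
v_2v_3,\quad v_3,\quad v_1,\quad v_1v_2.
\]
As free coefficients take $a_1=p_1v_3$ and $n-4$ of the monomials $v_2$, $v_1v_3$.

For $m=4$, append $p_1,p_2,p_3$, with coefficients $1,v_1,v_2$. We have
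\[
f=p_1p_3v_1+v_2^2p_3+v_1v_3p_3+p_1v_4^2+p_1v_3.
\]
The parities of its terms are those of
\[
v_2v_3v_4,\quad v_3v_4,\quad v_1v_4,\quad v_1v_2,\quad v_1v_2v_3.
\]
As free coefficients take $a_1=p_1p_3$ and $n-7$ of the monomials
\[
v_3,\quad v_4,\quad v_1v_3,\quad v_2v_3,\quad v_2v_4,\quad p_1v_4.
\]
In both cases all the parities are distinct.

\emph{The case $n\ge14$.} Write $n+1=3m+\varepsilon$ with $m\ge5$ and $0\le\varepsilon\le2$, and read indices modulo $m$. Append $p_1,\dots,p_m$, with coefficients $a_1=1$ and $v_1,\dots,v_{m-1}$. Then append $v_1^{-1},\dots,v_m^{-1}$, using
\[
v_j^{-1}p_{j-1}=v_{j-1}\cdot1,\qquad v_j^{-1}p_j=v_{j+1}\cdot1.
\]
The coefficient of $v_j^{-1}$ is $p_{j-1}p_j$, which has the parity of $v_{j-1}v_{j+1}$. As free coefficients take $\varepsilon$ of the monomials $p_1v_3$, $p_2v_4$. Put
\[
f=\sum_{j=1}^{m-1}p_j^{-1}(1+p_j)^2+v_m^{-1}(1+v_m)^2.
\]
After expansion, $f$ has degree two in the members of the list.

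Since $m\ge5$, the pairs $\{j-1,j+1\}$ differ from one another and from the pairs $\{j,j+1\}$. So all the parities are distinct. The polytope is the convex hull of the exponents of $p_1^{\pm1},\dots,p_{m-1}^{\pm1},v_m^{\pm1}$. These are a basis of $\Z^m$ and its negative, so the origin is an interior point.
\end{proof}

\section{The very general hypersurface section}\label{sec:main}

Let $Y\subset\P^N_k$ be a smooth projective variety of dimension $n+1\ge3$, and let $d\ge4$. Fix a datum as in Proposition~\ref{prop:data}, and let $\Phi$ be given by Lemma~\ref{lem:limit}.

We first specify the generality assumption. Choose affine coordinates $x_1,\dots,x_N$ centered at a point of $Y$, such that the tangent space there is $x_{n+2}=\dots=x_N=0$. There are polynomials
\[
g_j=x_j+(\text{terms of degree}\ge2),\qquad n+2\le j\le N,
\]
and a polynomial $g_0$ with $g_0(0)=1$, such that $g_{n+2},\dots,g_N$ define $Y$ on the open set $g_0\ne0$. Let $k_Y\subset k$ be a finitely generated field that contains $\sqrt{-1}$ and over which $Y$ and these choices are defined.

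Let $X\subset Y$ be the section of degree $d$ with affine equation $H(x)=0$. We assume that the coefficients of $H$ are algebraically independent over $k_Y$. This excludes a countable union of proper closed subsets of the space of equations. By Bertini's theorem, $X$ is smooth and integral.

Choose $c,\pi\in k$ algebraically independent over the field generated by $k_Y$ and the coefficients of $H$. Let $k_1$ be the field generated by all these elements.

\begin{proposition}\label{prop:rho}
Let $k_1\subset k_0\subset k$ with $k_0$ finitely generated, and regard $X$ as a $k_0$-variety. Let $M\ge1$, and let $V$ be the $\F_2$-vector space with basis $\epsilon_{ij}$, $1\le i\le M$, $1\le j\le m$. There are an extension $\Omega$ of $k_0(X^M)$ of infinite transcendence degree and a homomorphism
\[
\rho:\CH_0(X_\Omega)\to\textstyle\bigwedge^mV
\]
with the following properties.
\begin{enumerate}
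\item For each closed point $P$ of $X_\Omega$, the element $\rho(P)$ is decomposable.
\item We have $\rho(\delta_i)=\epsilon_{i1}\wedge\dots\wedge\epsilon_{im}$ for $1\le i\le M$.
\item If $k_0\subset F_0\subset\Omega$, then $\rho$ maps the image of $\CH_0(X_{F_0})$ into $\bigwedge^mV_0$, for a subspace $V_0$ of dimension at most $\trdeg_{k_0}F_0$. In particular, $\rho$ vanishes on cycles defined over $k_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The valuations.} Define a polynomial $\Psi$ of degree $d$ by
\[
H(\pi\xi_1,\dots,\pi\xi_N)=\Phi(\xi_1,\dots,\xi_{n+1})+\pi\Psi(\xi_1,\dots,\xi_N).
\]
The coefficients of $\Psi$, together with $c$ and $\pi$, are algebraically independent generators of $k_1$ over $k_Y$. Take the $\pi$-adic valuation of $k_1$ that is trivial on the subfield generated by $k_Y$, $c$ and these coefficients, and extend it to a discrete valuation of $k_0$ with finitely generated residue field. Let $R$ be the valuation ring, $\varpi$ a uniformizer and $k'$ the residue field. Then $k'\supset k_Y(c)$.

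Next, extend the valuation of $k_Y(c)$ at $c=\infty$ to a discrete valuation of $k'$. Completing and applying Cohen's structure theorem, we obtain an embedding $k'\subset\kappa((s))$, with $\kappa$ algebraically closed, under which $c$ has a pole. Form $E$ and $L$ as in \eqref{eq:L}, with $e=mM$ variables $t_{ij}$. Choosing a coefficient field for the completion of $R$ gives
\[
R\subset k'[[\varpi]]\subset L[[\varpi]].
\]
Put $\Omega=L((\varpi))$. It has infinite transcendence degree over each finitely generated subfield.

\emph{The model.} Substitute $\xi_i=\xi_i(v,y)$ for $i\le n+1$, as in Lemma~\ref{lem:limit}. In $\G_{\mathrm m}^m\times\A^r\times\A^{N-n-1}$ over $R$, with coordinates $v,y,\xi_{n+2},\dots,\xi_N$, define $\sU$ by
\[
\Phi+\pi\Psi=0,\qquad\pi^{-1}g_j(\pi\xi)=0\quad(n+2\le j\le N),\qquad g_0(\pi\xi)\ne0.
\]
These equations have coefficients in $R$. The generic fiber of $\sU$ is an open subscheme of $X$. Modulo $\varpi$, the polynomial $\pi^{-1}g_j(\pi\xi)$ becomes $\xi_j$, and $g_0(\pi\xi)$ becomes $1$. So the special fiber is the scheme $U_{k'}$ of \eqref{eq:U}.

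The specialization homomorphism of \cite[\S20.3]{Fulton} sends a closed point of the generic fiber to the special fiber of its closure. It does not require properness. We define $\rho$ as the composition
\[
\CH_0(X_\Omega)\to\CH_0(\sU_\Omega)\xrightarrow{\spe}\CH_0(U_L)\xrightarrow{\theta}\mathrm k_m(L)\xrightarrow{\val}\textstyle\bigwedge^mV,
\]
where the first map is restriction and $\epsilon_{ij}=\val(t_{ij})$.

\emph{Proof of (1).} We may assume that $P\in\sU_\Omega$. A point of its closure in the special fiber is the center of a valuation of $\Omega(P)$ extending that of $\Omega$. Since $\Omega$ is complete, there is only one such valuation. Thus $\spe(P)$ is zero or a multiple of a single closed point of $U_L$. Now apply Lemma~\ref{lem:norm}.

\emph{The embedding of $k_0(X^M)$, and proof of (2).} Fix $i$. Set $v_j=t_{ij}$ for $1\le j\le m$, and $y_2=\dots=y_r=0$. Equation \eqref{eq:U} becomes
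\[
y_1=c^{-1}\big(y_1^2+f/a_1\big),
\]
with $f/a_1\in E$ and $c^{-1}\in s\kappa[[s]]$. By Hensel's lemma it has a solution in $sE[[s]]$. This gives a point $P_i\in U(L)$ with
\[
\val\theta(P_i)=\epsilon_{i1}\wedge\dots\wedge\epsilon_{im}.
\]
At $P_i$, the Jacobian matrix of the equations of $\sU$ with respect to the variables $y_1,\xi_{n+2},\dots,\xi_N$ is diagonal. Its entries are $a_1(2y_1-c),1,\dots,1$, all of which are non-zero.

Lift the remaining $n$ coordinates $v_1,\dots,v_m,y_2,\dots,y_r$ of each $P_i$ to $L[[\varpi]]$. Each residue class is uncountable, so we can choose these $nM$ lifts algebraically independent over $k_0$. Hensel's lemma completes them to points of $\sU(L[[\varpi]])$ reducing to $P_1,\dots,P_M$. The resulting $\Omega$-point of $X^M$ has $nM$ algebraically independent coordinates, so it lies over the generic point. It therefore defines an embedding $k_0(X^M)\subset\Omega$, for which $\spe(\delta_i)=P_i$.

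\emph{Proof of (3).} The ring $F_0\cap L[[\varpi]]$ is a discrete valuation ring with uniformizer $\varpi$. Its residue field $L_0\subset L$ satisfies $\trdeg_{k'}L_0\le\trdeg_{k_0}F_0$. Specialization commutes with the base change to $L[[\varpi]]$, which is flat and preserves the uniformizer. By Proposition~\ref{prop:pairing}, $\theta\circ\spe$ thus sends cycles defined over $F_0$ into the image of $\mathrm k_m(L_0)$. Lemma~\ref{lem:trdeg} completes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
Let $Y\subset\P^N_k$ be a smooth projective variety of dimension $n+1\ge3$, and let $X\subset Y$ be a very general hypersurface section of degree $d\ge4$. For all $M\ge1$,
\[
\ell_M(X)=M\qquad\text{and}\qquad e_M(X)\ge M\cdot\max\{2,\lfloor(n+1)/3\rfloor\}.
\]
\end{theorem}

\begin{proof}
Suppose that $\delta^{(M)}=z+z_0+2z'$ in $\CH_0(X_{k(X^M)})$, with $z$ effective and $z_0$ defined over $k$. The cycles and the rational equivalence involve finitely many elements of $k$. We may thus choose a finitely generated $k_0\supset k_1$ such that $z_0$ is defined over $k_0$ and the relation holds over $k_0(X^M)$.

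Let $\Omega$ and $\rho$ be given by Proposition~\ref{prop:rho}. Then $\rho(z)=\rho(\delta^{(M)})=\omega$, in the notation of Lemma~\ref{lem:rank}. The effective cycle $z_\Omega$ is a sum of at most $\deg z$ closed points. So $\omega$ is a sum of at most $\deg z$ decomposable elements, and $\deg z\ge M$.

For the second assertion, let $F=k(X^M)(u)$, with $u$ a finite set of variables. Suppose that $\delta^{(M)}$ is congruent modulo $2\CH_0(X_F)$ to a cycle $z$ defined over $F_0$, where $k\subset F_0\subset F$. The extension $F_0/k$ is finitely generated, say $F_0=k(w_1,\dots,w_l)$. Choose a finitely generated $k_0\supset k_1$ so large that the $w_i$ lie in $k_0(X^M)(u)$, the cycle $z$ is defined over $F_1=k_0(w_1,\dots,w_l)$, and the congruence holds over $k_0(X^M)(u)$. This last field is linearly disjoint from $k$ over $k_0$, so $\trdeg_{k_0}F_1=\trdeg_kF_0$.

Extend the embedding of Proposition~\ref{prop:rho} to $k_0(X^M)(u)\subset\Omega$. By properties (2) and (3), $\omega=\rho(z)$ lies in $\bigwedge^mV_0$ with $\dim V_0\le\trdeg_kF_0$. Lemma~\ref{lem:rank} gives $\trdeg_kF_0\ge mM$.
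\end{proof}

\begin{corollary}\label{cor:main}
Let $X$ be as in Theorem~\ref{thm:main}.

1. For each $M\ge1$ there is a zero-cycle of degree $M-1$ on $X_{k(X^M)}$ that is not rationally equivalent to an effective cycle. In particular, $X$ has unbounded $\CH_0$.

2. A variety stably birational to $\Sym^MX$ has dimension at least
\[
M\cdot\max\{2,\lfloor(n+1)/3\rfloor\}.
\]
In particular, $\Sym^MX$ and $\Sym^{M'}X$ are not stably birational if $M\ge4M'\ge4$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:basic}. For the last assertion, note that $4\max\{2,\lfloor(n+1)/3\rfloor\}>n$ for all $n\ge2$.
\end{proof}

\begin{remark}
Taking $Y$ to be a complete intersection gives the same conclusions for very general complete intersections of dimension at least two that have an equation of degree at least four.
\end{remark}

\end{document}
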